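\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{assH}{Assumption H}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[The Leibovich--Stewartson criterion]{The Leibovich--Stewartson criterion for vortex columns: sufficiency and sharpness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Leibovich--Stewartson condition, satisfied at a single radius, implies that a vortex column $V(r)e_\theta+W(r)e_z$ has infinitely many unstable modes for the $3$D Euler equations. The profiles need only be $C^1$, with strain vanishing on the axis and at infinity. The result is sharp: the positive limits of growth rates at large wavenumbers form exactly the interval $(0,\sigma_*]$, where $\sigma_*$ is the maximal Leibovich--Stewartson rate. We also show that the unstable modes control the growth of the linearized flow in $L^2$, and we obtain the ring mode asymptotics without assuming that the ring is at a critical point of the growth rate. For the Batchelor vortex, linear and nonlinear instability follow for $0<q<\sqrt2$, which is the whole range in which growth rates of order one persist at large wavenumbers.
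\end{abstract}
\maketitle

\section{Introduction}

A vortex column is a velocity field
\[
v=V(r)e_\theta+W(r)e_z
\]
in cylindrical coordinates. Every such field is a stationary solution of the incompressible $3$D Euler equations. The standard example is the Batchelor vortex
\begin{equation}\label{batchelor}
V=\frac qr(1-\ee^{-r^2}),\qquad W=\ee^{-r^2},\qquad q>0.
\end{equation}
Write $\Omega=V/r$ and $\Gamma=rV$. On the basis of a formal expansion at large wavenumbers, Leibovich and Stewartson \cite{LS} asserted that a column is unstable whenever
\begin{equation}\label{LS}
V\Omega'\,\big(\Omega'\Gamma'+(W')^2\big)<0\quad\text{at some radius.}
\end{equation}

The modes behind this prediction, called ring modes, were constructed rigorously by Albritton and O\.za\'nski \cite[Theorem 1.1]{AO}. Their theorem concerns smooth profiles with $-\Gamma'/W'$ between two positive constants. It requires a radius $r_0$ and a wavenumber ratio $\beta$ such that $r_0$ is a nondegenerate minimum of $\beta W-\Omega$, no other radius gives the same value of this function, and $r_0$ is also a critical point of a function describing the growth rate. They verify this for \eqref{batchelor} when $q<\log2/\sqrt{1-\log 2}\approx1.251$, and show that it fails for $q$ near $\sqrt2$, although \eqref{LS} holds for all $q<\sqrt2$. They suggest that the criterion \eqref{LS} needs to be supplemented by conditions of this kind. We know of no later improvement.

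Here we prove that none of these structural conditions is needed, and that \eqref{LS} is also necessary for growth rates of order one at large wavenumbers.

\subsection{The linearized equations}
We make the following assumption throughout.

\begin{assH}
The functions $\Omega,W\in C^1((0,\infty))$ are bounded, and the strain $\Sigma:=(r^2(\Omega')^2+(W')^2)^{1/2}$ tends to $0$ as $r\to0$ and as $r\to\infty$.
\end{assH}

This is implied by Assumption A of \cite{AO}. We consider perturbations proportional to $\ee^{i(\alpha z-n\theta-\omega t)}$, with $n\in\Z$ and $\alpha\in\mathcal A$. Here $\mathcal A=\R$ for the domain $\R^3$, and $\mathcal A=(2\pi/\ell)\Z$ for the domain $\R^2\times(\R/\ell\Z)$. Set
\[
Z=\Gamma'/r,\qquad \Phi=2\Omega Z,\qquad \gamma=\alpha W-n\Omega-\omega,\qquad k=(\alpha^2+n^2/r^2)^{1/2}.
\]
The linearized operator is $Lu=-\mathbb P(v\cdot\nabla u+u\cdot\nabla v)$, where $\mathbb P$ is the Leray projection. On divergence-free $L^2$ fields it decomposes into bounded operators $L_{n,\alpha}$. For $\lambda=-i\omega$, the equation $(\lambda-L_{n,\alpha})u=f$ reads
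\begin{equation}\label{lin}
\begin{aligned}
i\gamma u_r-2\Omega u_\theta+p'&=f_r,&\qquad i\gamma u_\theta+Zu_r-inp/r&=f_\theta,\\
i\gamma u_z+W'u_r+i\alpha p&=f_z,& (ru_r)'-inu_\theta+i\alpha ru_z&=0.
\end{aligned}
\end{equation}
An \emph{unstable mode} is a solution of \eqref{lin} on $(0,\infty)$ with $f=0$, $0\ne u\in L^2(r\dd r)$ and \emph{growth rate} $\im\omega>0$. For such a solution $p',kp\in L^2(r\dd r)$. The axis has zero $H^1$ capacity, so the equations hold across it, and unstable modes are exactly the eigenfunctions of $L_{n,\alpha}$ with $\re\lambda>0$.

\subsection{Linear instability}
The \emph{Leibovich--Stewartson rate} $\sigma(r)\ge0$ is defined by
\[
\sigma^2:=\max\Big\{0,\,-\frac{2V\Omega'(\Omega'\Gamma'+(W')^2)}{\Sigma^2}\Big\}=\max\Big\{0,\,-2r\Omega\Omega'-\frac{4\Omega^2r^2(\Omega')^2}{\Sigma^2}\Big\},
\]
with $\sigma=0$ where $\Sigma=0$. Since $\sigma^2\le2|\Omega|\Sigma$, the function $\sigma$ is continuous and tends to $0$ at $0$ and $\infty$. Let $\sigma_*:=\max\sigma$. Then \eqref{LS} says that $\sigma_*>0$.

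\begin{thm}[The criterion and its converse]\label{thm1}
Let $s>0$. There is a sequence of unstable modes with $(n_j,\alpha_j)\in\Z\times\mathcal A$, $|n_j|+|\alpha_j|\to\infty$ and $\im\omega_j\to s$ if and only if $s\le\sigma_*$. In particular, \eqref{LS} implies the existence of infinitely many unstable modes, for every axial period $\ell$.
\end{thm}

Our second result says that the linearized flow has no exponential growth beyond that of its modes.

\begin{thm}[Growth bound]\label{thm2}
Let $S$ be the supremum of the growth rates of the unstable modes with $(n,\alpha)\in\Z\times\mathcal A$, and $S=0$ if there are none. Then $\|\ee^{tL}\|_{L^2\to L^2}\le C_s\ee^{st}$ for all $s>S$ and $t\ge0$.
\end{thm}

At a nondegenerate radius we also recover the expansion of \cite{LS}.

\begin{thm}[Ring modes]\label{thm3}
Suppose that $\Omega,W$ are $C^3$ near $r_0>0$ and that $\sigma_0:=\sigma(r_0)>0$. Let $\beta\in\R$ be such that $\Lambda:=\beta W-\Omega$ satisfies $\Lambda'(r_0)=0$ and $\Lambda_2:=\Lambda''(r_0)\ne0$. Assume that for every compact $J\subset(0,\infty)$ there is $\kappa>0$ with
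\begin{equation}\label{sublevel}
|\{r\in J:|\Lambda(r)-\Lambda(r_0)|\le y\}|\lesssim y^\kappa\qquad(y>0).
\end{equation}
Put $k_0^2=\beta^2+r_0^{-2}$. For each $m\ge1$ and all large $n$ there is an unstable mode with $\alpha=\beta n$ and
\[
\omega=n\Lambda(r_0)+i\sigma_0+(\operatorname{sgn}\Lambda_2-i)(2m-1)\Big(\frac{\sigma_0|\Lambda_2|}{8k_0^2}\Big)^{1/2}n^{-1/2}+O(n^{-1}).
\]
If also $\Lambda(r)\neq\Lambda(r_0)$ for all $r\ne r_0$, then the energy of these modes concentrates at $r_0$, and suitable multiples of $u_r(r_0+n^{-3/4}\xi)$ converge in $L^2_{\rm loc}(\R)$ to
\[
w_m(\xi):=\ee^{-\varrho\xi^2/2}H_{m-1}(\varrho^{1/2}\xi),\qquad \varrho^2=ik_0^2\Lambda_2/\sigma_0,\quad\re\varrho>0,
\]
where $H_{m-1}$ is the Hermite polynomial of degree $m-1$.
\end{thm}

Condition \eqref{sublevel} holds for all real analytic profiles, and also under Assumption A of \cite{AO}. The remainder in \cite{AO} is $O(n^{-1+\delta})$. That paper also proves a uniqueness statement and weighted eigenfunction estimates, which we do not pursue.

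\subsubsection{Related results and methods}
Condition \eqref{LS} also arises from geometric optics \cite{ES,Eck}. Short-wave methods \cite{FV,LH,Vis} give exponential growth of the semigroup and identify its essential spectral radius, but they do not produce eigenvalues. Further asymptotic analysis of the modes can be found in \cite{BG}. For $W=0$ and a class of stable profiles, Gallay and Smets \cite{GS} proved that the $L^2$ growth bound is zero. Our proof of Theorem~\ref{thm2} follows their strategy of obtaining a uniform resolvent estimate by contradiction.

Under Assumption H there is no model operator to perturb from, so we do not use the gluing method of \cite{AO}. We instead compute the exponential size of an Evans function. The limit of its normalized logarithm turns out not to be harmonic, and this forces zeros. This use of subharmonicity is modelled on the proof of the Thouless formula by Craig and Simon \cite{CS}. The step from a local eigenvalue to a true one is in the spirit of the passage from quasimodes to resonances of Tang and Zworski \cite{TZ}.

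\subsection{Nonlinear instability}
Combining Theorem~\ref{thm1} with \cite[Theorem 1.2]{AO} gives the following, where $\T=\R/\Z$.

\begin{cor}\label{cor}
Let $v$ be a vortex column with $\nabla^jv\in L^\infty$ for all $j\ge0$ and $|\curl v|+r|\nabla\curl v|\lesssim r^{-c}$ for some $c>0$. Suppose that \eqref{LS} holds. Then there is $Q\in(1,2)$ with the following property. For each $N\ge2$ there is $\delta>0$ such that, for every $\ep>0$, some strong Euler solution $\tilde v$ on $\R^2\times\T\times[0,T_\ep]$ satisfies
\[
\|\curl(\tilde v(0)-v)\|_{L^Q\cap H^N}\le\ep,\qquad\|\tilde v(T_\ep)-v\|_{L^\infty}\ge\delta.
\]
This applies to the Batchelor vortex for every $0<q<\sqrt2$.
\end{cor}

For $q\ge\sqrt2$, Theorem~\ref{thm1} shows that the growth rates of the Batchelor vortex tend to zero at large wavenumbers. It does not decide stability there. Weakly unstable centre modes with small $n$ are reported for some $q>\sqrt2$ in \cite{SB,Hea}, and we do not construct them.

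Section~\ref{sec2} proves the existence part of Theorem~\ref{thm1}. Section~\ref{sec3} proves the converse and Theorem~\ref{thm2}. Theorem~\ref{thm3} and Corollary~\ref{cor} are proved in Sections~\ref{sec4} and~\ref{sec5}, and the Batchelor vortex is treated in Appendix~\ref{app}.

\section{Proof of Theorem~\ref{thm1}: existence}\label{sec2}

It suffices to treat $\mathcal A=(2\pi/\ell)\Z$. We consider sequences of wavenumbers
\begin{equation}\label{seq}
(n_j,\alpha_j)=K_j(\bar n,\bar\alpha)+d_j,\qquad K_j\to\infty,\quad d_j\to d\in\R^2,\quad(\bar n,\bar\alpha)\ne0,
\end{equation}
and write
\[
\Lambda=\bar\alpha W-\bar n\Omega,\qquad \bar k=(\bar\alpha^2+\bar n^2/r^2)^{1/2},\qquad b=\frac{4\bar n^2\Omega^2}{r^2\bar k^2}-\Phi=-2r\Omega\Omega'-\frac{4\Omega^2\bar\alpha^2}{\bar k^2}.
\]
If $\Lambda'(r)=0$ and $\Sigma(r)\neq0$, then $\bar\alpha^2/\bar k^2=r^2(\Omega')^2/\Sigma^2$ at $r$. Hence
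\begin{equation}\label{bsigma}
\max\{b,0\}=\sigma^2\ \text{ where }\Lambda'=0,\qquad b\le0\ \text{ where }\Omega'=0.
\end{equation}
Given a base radius $r_0$, we put $\omega=\alpha_jW(r_0)-n_j\Omega(r_0)+\zeta$. Then $\gamma=\tau_j(r)-\zeta$ with $\tau_j$ real, and
\begin{equation}\label{tau}
\tau_j=K_j(\Lambda-\Lambda(r_0))+O(|r-r_0|),\qquad\tau_j'=K_j\Lambda'+O(1).
\end{equation}
Estimates are for large $j$, and are uniform for $r$ in compact subsets of $(0,\infty)$ and $\zeta$ in compact subsets of $\C_+=\{\im\zeta>0\}$. We write $\jb\tau=(1+\tau^2)^{1/2}$.

The proof has the following steps.
\begin{itemize}
\item Section~\ref{s21}. We define an Evans function whose zeros give unstable modes.
\item Section~\ref{s22}. We compute the growth of the transfer matrix.
\item Section~\ref{s23}. We find zeros when $W'/\Omega'$ is locally constant.
\item Section~\ref{s24}. We solve an inner problem at a strict local minimum of $\Lambda$.
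\item Section~\ref{s25}. We pass from the inner problem to the half-line and conclude.
\end{itemize}

\subsection{The Evans function}\label{s21}
Let $f=0$ in \eqref{lin}, and set $\psi=ru_r$, $P=ip/\gamma$ and $g=\alpha W'-nZ/r$. The system is equivalent to
\begin{equation}\label{uP}
u_\theta=iZu_r/\gamma-inP/r,\qquad u_z=iW'u_r/\gamma+i\alpha P,
\end{equation}
together with
\begin{equation}\label{sys}
\psi'=\frac g\gamma\psi+rk^2P,\qquad P'=\Big(1-\frac\Phi{\gamma^2}\Big)\frac\psi r-\frac g\gamma P.
\end{equation}
Note that $g=\gamma'-2n\Omega/r$, and that $|g|/k$ and $\Phi$ are bounded on $(0,\infty)$ uniformly in $(n,\alpha)$. In the variables $Y_\pm=(rk)^{-1/2}\psi\pm(rk)^{1/2}P$, the vector $Y=(Y_+,Y_-)$ solves
\begin{equation}\label{Y}
Y'=kAY,\qquad A=\begin{pmatrix}1-\ep_2&\ep_1-\ep_2\\\ep_1+\ep_2&\ep_2-1\end{pmatrix},\qquad\ep_1=\frac g{k\gamma}-\frac{\alpha^2}{2rk^3},\quad\ep_2=\frac\Phi{2\gamma^2}.
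\end{equation}
Since $|\tau_j|\lesssim K_j$, we have $|\ep_1|\lesssim\jb{\tau_j}^{-1}$ and $|\ep_2|\lesssim\jb{\tau_j}^{-2}$. Let $T_j(r_2,r_1)$ be the transfer matrix of \eqref{Y} from $r_1$ to $r_2$. It is holomorphic in $\zeta$ and has determinant $1$, so $\|T_j^{-1}\|=\|T_j\|$. The Hermitian part of $A$ is at most $1+|\ep_1|^2/2+2|\ep_2|$. Therefore
\begin{equation}\label{crude}
\log\|T_j(r_2,r_1)\|\le\int_{r_1}^{r_2}\big(1+C\jb{\tau_j}^{-2}\big)k\dd r\qquad(r_1<r_2).
\end{equation}

\begin{lemma}[Invariant cones]\label{cone}
Suppose that $|\ep_1|+|\ep_2|\le1/10$ on an interval, and that $Y\ne0$ solves \eqref{Y} with $|Y_-|\le|Y_+|$ at the left endpoint. Let $x=\int k\dd r$ be measured from that endpoint, and let $w=Y_-/Y_+$. Then $|w|\le1$,
\begin{gather}
|w(x)|\le\ee^{-x}+2\int_0^x\ee^{x'-x}(|\ep_1|+|\ep_2|)\dd x'\le\ee^{-x}+\tfrac15,\label{wbound}\\
\partial_x\log|Y_+|=1+\re\big(-\ep_2+(\ep_1-\ep_2)w\big)\ge\tfrac45.\label{Ygrowth}
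\end{gather}
The same holds from right to left, with $Y_+$ and $Y_-$ exchanged and $\ep_1$ replaced by $-\ep_1$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{ric}
\partial_xw=\ep_1+\ep_2-2(1-\ep_2)w-(\ep_1-\ep_2)w^2.
\end{equation}
So $\partial_x|w|\le2(|\ep_1|+|\ep_2|)-|w|$ as long as $|w|\le1$. The claims follow.
\end{proof}

We fix $y_0>\sigma_*+1$ so large that $|g|/(ky_0)+|\Phi|/y_0^2\le1/20$ for all $r$ and $(n,\alpha)\neq0$. For $\zeta=iy_0$ and large $j$, the smallness hypothesis of Lemma~\ref{cone} then holds on any given compact interval.

Let $0<\delta<\sigma_*$, and choose $R_-<R_+$ such that $\Sigma\le\delta$ outside $(R_-,R_+)$. Let $\mathbb H=\{\im\zeta>\delta\}$.

\begin{lemma}\label{weyl}
There are solutions $Y^L,Y^R$ of \eqref{Y}, holomorphic in $\zeta\in\mathbb H$, such that:
\begin{enumerate}
\item[(i)] their velocities belong to $L^2(r\dd r)$ on $(0,R_-)$ and on $(R_+,\infty)$, respectively;
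\item[(ii)] $\log|Y^L(R_-)|$ and $\log|Y^R(R_+)|$ are $O(\log K_j)$, locally uniformly in $\mathbb H$;
\item[(iii)] for $\zeta=iy_0$ we have $|Y^L_-|\le|Y^L_+|$ at $R_-$ and $|Y^R_+|\le|Y^R_-|$ at $R_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying \eqref{lin} by $r\bar u$ gives
\[
(\re p\bar\psi)'=-r\big[\im\zeta\,|u|^2+\re\big(u_r(r\Omega'\bar u_\theta+W'\bar u_z)\big)\big]\le-\tfrac\delta2r|u|^2\quad\text{outside }(R_-,R_+).
\]
For $0<\epsilon<R_-$, take the solution with $\psi(\epsilon)=0$ and $P(\epsilon)=1$. It has $\re p\bar\psi\le0$ at $R_-$. We may therefore divide it by the nonvanishing holomorphic function $(\psi-p)(R_-)$. After this normalization,
\[
\tfrac12\le|\psi(R_-)|^2+|p(R_-)|^2\le1,\qquad\int_\epsilon^{R_-}|u|^2r\dd r\le\frac1\delta.
\]
By Montel's theorem the data at $R_-$ converge along a sequence $\epsilon\to0$. This defines $Y^L$. Property (i) follows from Fatou's lemma, and (ii) from $\delta\le|\gamma|\lesssim K_j$. For $\zeta=iy_0$, \eqref{sys} gives
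\[
(\re\psi\bar P)'\ge rk^2|P|^2+\Big(1-\frac{|\Phi|}{y_0^2}\Big)\frac{|\psi|^2}r-\frac{2|g|}{y_0}|\psi||P|\ge0.
\]
Since $|Y_+|^2-|Y_-|^2=4\re\psi\bar P$, we obtain (iii). The construction of $Y^R$ is the same, with $\psi(1/\epsilon)=0$ and the normalization $(\psi+p)(R_+)=1$.
\end{proof}

The \emph{Evans function} $D_j(\zeta):=\det(Y^L,Y^R)$ is independent of $r$ and holomorphic in $\mathbb H$. Each zero of $D_j$ gives an unstable mode with growth rate $\im\zeta$.

\subsection{Growth of the transfer matrix}\label{s22}
Let $I=[r_-,r_+]\subset(0,\infty)$. Call a function $F(r,\tau)$ on $I\times\R$ \emph{admissible} if it is continuous and $|F|\lesssim\jb\tau^{-2}$. Suppose that $N_j\to\infty$ and that $\mu$ is a measure on $I\times\R$, carried by $\{\Lambda'(r)=0\}$, with $\int\jb\tau^{-2}\dd\mu<\infty$ and
\begin{equation}\label{meas}
\frac1{N_j}\int_IF(r,\tau_j(r))\,k\dd r\to\int F\dd\mu\qquad\text{for all admissible }F.
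\end{equation}
Using the principal square root, define
\[
h(r,\gamma):=\re\sqrt{1+b(r)/\gamma^2}\ge0,\qquad U(\zeta):=\int\big(h(r,\tau-\zeta)-1\big)\dd\mu.
\]
The function $U$ is continuous in $\C_+$.

\begin{prop}\label{growth}
Assume \eqref{meas}.
\begin{enumerate}
\item[(a)] If $\zeta_j\to\zeta\in\C_+$, then $\limsup N_j^{-1}\big(\log\|T_j(r_+,r_-;\zeta_j)\|-\int_Ik\big)\le U(\zeta)$.
\item[(b)] If $\zeta=iy_0$ and $Y\ne0$ solves \eqref{Y} with $|Y_-(r_-)|\le|Y_+(r_-)|$, then
\[
N_j^{-1}\Big(\log\frac{|Y_+(r_+)|}{|Y_+(r_-)|}-\int_Ik\Big)\to U(iy_0).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Call a sequence $r_j\in I$ \emph{slow} if $\Lambda'(r_j)\to0$ and $\tau_j(r_j)$ is bounded; subsequences of the indices $j$ are allowed. Let $F$ be admissible. Suppose that $F_j(r)\le C\jb{\tau_j(r)}^{-2}$, and that $F_j(r_j)-F(r_j,\tau_j(r_j))\to0$ along slow sequences. Then
\begin{equation}\label{fatou}
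\limsup\frac1{N_j}\int_IF_j\,k\dd r\le\int F\dd\mu.
\end{equation}
Indeed, by \eqref{meas} the set where $|\tau_j|\ge R$ or $|\Lambda'|\ge\eta$ contributes at most $C\int_{|\tau|\ge R}\jb\tau^{-2}\dd\mu$ to the upper limit of $N_j^{-1}\int(F_j-F)k$. On its complement $F_j-F$ is uniformly small, if $R$ is fixed, $\eta$ is small and $j$ is large.

We use the variable $x=\int_{r_-}^rk$. By \eqref{tau}, $\partial_x\tau_j=\Lambda'/\bar k+o(1)$, which is bounded. Suppose that $r_j$ is slow and $(r_j,\tau_j(r_j))\to(r,\tau)$. Then, on $x$-intervals of fixed length about $r_j$, the matrix $A$ converges uniformly to the constant matrix $A^\infty(r,\tau)$ given by
\[
\ep_1=-\frac{2\bar n\Omega}{r\bar k(\tau-\zeta)},\qquad\ep_2=\frac\Phi{2(\tau-\zeta)^2}.
\]
Its eigenvalues are $\pm(1-2\ep_2+\ep_1^2)^{1/2}=\pm(1+b/(\tau-\zeta)^2)^{1/2}$.

(a) Fix $X>0$. Let $F_j(r)+1$ be $X^{-1}$ times the logarithm of the norm of the transfer matrix over the $x$-interval of length $X$ starting at $r$. Cut $I$ into such intervals and average over the position of the cuts. This gives
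\[
\log\|T_j(r_+,r_-)\|-\int_Ik\le\int_IF_j\,k\dd r+CX.
\]
By \eqref{crude}, $F_j\le C_X\jb{\tau_j}^{-2}$. So \eqref{fatou} applies with $F=X^{-1}\log\|\ee^{XA^\infty}\|-1$. We have $h-1\le F\le C\jb\tau^{-2}$ uniformly in $X$, and $F\to h-1$ as $X\to\infty$. Dominated convergence gives (a).

(b) By \eqref{Ygrowth}, we must integrate $F_j=\re(-\ep_2+(\ep_1-\ep_2)w)$. Since $\tau_j$ is uniformly Lipschitz in $x$, \eqref{wbound} gives $|w|\lesssim\ee^{-x}+\jb{\tau_j}^{-1}$. Hence
\begin{equation}\label{Fj}
|F_j|\lesssim\ee^{-x}+\jb{\tau_j}^{-2}.
\end{equation}
Up to an error $O(N_j^{1/2})=o(N_j)$ in the integral, we may disregard both the term $\ee^{-x}$ and the layer $x\le N_j^{1/2}$.

Take a slow sequence outside this layer, and centre $x$ at $r_j$. Along a subsequence, $w$ converges to a solution of \eqref{ric} on $(-\infty,0]$, with constant coefficients and $|w|\le1$. The difference of two such solutions solves a linear equation whose coefficient has real part less than $-1$. It is bounded on $(-\infty,0]$, so it vanishes. The limit is therefore invariant under translations, that is, constant. Thus $(1,w)$ is an eigenvector of $A^\infty$, and its eigenvalue $1-\ep_2+(\ep_1-\ep_2)w$ has positive real part. It follows that $F_j\to h-1$ along the sequence. Applying \eqref{fatou} to $\pm F_j$ proves (b).
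\end{proof}

The next lemma converts such asymptotics into information about zeros.

\begin{lemma}\label{zeros}
Let $\mathcal D_j$ be holomorphic in $\mathbb H$, and let $U_j=N_j^{-1}\log|\mathcal D_j|-c_j$ with $c_j\in\R$. Let $U$ be continuous in $\mathbb H$, and harmonic in a connected open set $G\subset\mathbb H$ containing $iy_0$. Suppose that
\[
\limsup U_j(\zeta_j)\le U(\zeta)\ \text{ whenever }\zeta_j\to\zeta\in\mathbb H,\qquad U_j(iy_0)\to U(iy_0).
\]
If infinitely many $\mathcal D_j$ have no zero in a disc $\mathcal B\subset\mathbb H$, then a subsequence of $U_j$ converges locally uniformly in $\mathcal B$ to a harmonic function which equals $U$ on $\mathcal B\cap G$.
\end{lemma}

\begin{proof}
We keep only those $j$. The $U_j$ are subharmonic, locally uniformly bounded above, and bounded at $iy_0$. By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hor}, a subsequence converges in $L^1_{\rm loc}(\mathbb H)$ to a subharmonic $U_\infty$, and $\limsup U_j\le U_\infty$ everywhere, with equality almost everywhere. So $U_\infty\le U$ almost everywhere, hence everywhere, and $U_\infty(iy_0)\ge U(iy_0)$. The maximum principle gives $U_\infty=U$ in $G$. In $\mathcal B$ the $U_j$ are harmonic, so the convergence is locally uniform there.
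\end{proof}

We first apply this with $N_j=K_j$. Let $E=\{r:\Lambda(r)=\Lambda(r_0)\}$. Then $\Lambda'=0$ almost everywhere on $E$. Off $E$ we have $|\tau_j|\to\infty$. On $E$ the $\tau_j$ converge to a function $\tau_\infty$, which is zero if $d=0$. By dominated convergence, \eqref{meas} holds on every compact interval $I$, and the corresponding function $U$ is
\begin{equation}\label{UI}
U_I(\zeta)=\int_{E\cap I}\big(h(r,\tau_\infty(r)-\zeta)-1\big)\bar k\dd r.
\end{equation}
We claim that the two limit hypotheses of Lemma~\ref{zeros} hold for
\begin{equation}\label{Uj}
U_j=K_j^{-1}\Big(\log|D_j|-\int_{R_-}^{R_+}k\Big),\qquad U=U_{[R_-,R_+]}.
\end{equation}
The first follows from Proposition~\ref{growth}(a) and Lemma~\ref{weyl}(ii). For $\zeta=iy_0$, Lemmas~\ref{cone} and~\ref{weyl}(iii) give $|Y^L_-|\le\frac12|Y^L_+|$ at $R_+$, and so
\begin{equation}\label{Dlow}
\tfrac12|Y_+^L||Y_-^R|\le|D_j(iy_0)|\le\tfrac32|Y_+^L||Y_-^R|\qquad\text{at }R_+.
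\end{equation}
The second hypothesis now follows from Proposition~\ref{growth}(b) and Lemma~\ref{weyl}(ii),(iii).

\subsection{The case of constant slope}\label{s23}
Let $s\in(0,\sigma_*]$, and choose $r_*$ with $\sigma(r_*)=s$. Then $\Omega'(r_*)\ne0$. We take $\delta=s/2$ and $r_*\in(R_-,R_+)$.

Suppose first that $W'/\Omega'$ equals a constant $\chi$ near $r_*$. Take $r_0=r_*$ and $(\bar n,\bar\alpha)=(\chi,1)$, so that $E$ contains a neighbourhood of $r_*$. By Dirichlet's approximation theorem there are $K_j=\alpha_j\in(2\pi/\ell)\N$ and $n_j\in\Z$ satisfying \eqref{seq} with $d=0$. By \eqref{bsigma} and \eqref{UI}, the function $U$ in \eqref{Uj} is harmonic in $G=\mathbb H\setminus\{iy:y\le\sigma_*\}$.

Suppose that infinitely many $D_j$ have no zero in a small disc $\mathcal B$ centred at $is$. Since $G$ is dense and $U$ is continuous, Lemma~\ref{zeros} shows that $U$ is harmonic in $\mathcal B$. Now each function $\zeta\mapsto h(r,-\zeta)$ is continuous, nonnegative, and harmonic where it is positive. Hence it is subharmonic. Choose $y<s$ with $iy\in\mathcal B$. For $r$ near $r_*$ we have $b(r)>y^2$, so this function vanishes at $iy$ and is positive off the imaginary axis. Thus the mean of $U$ over small circles about $iy$ is strictly larger than $U(iy)$, a contradiction. So $D_j$ has zeros converging to $is$, as required.

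\subsection{The inner problem}\label{s24}
In the remaining case we will work near a strict local minimum of $\Lambda$. Nothing is assumed about the shape of $\Lambda$ there.

\begin{prop}\label{inner}
Suppose that the minimum of $\Lambda$ over $I=[r_-,r_+]$ is attained only at an interior point $r_0$, and that $\sigma_0:=\sigma(r_0)>\delta$. There is a sequence $K_j\to\infty$ in $(2\pi/\ell)\N$ such that, for any bounded $d_j$, the following holds along a subsequence. There are $\tau_0\ge0$ and $\zeta_j\to\tau_0+i\sigma_0$ for which \eqref{Y} has a nontrivial solution with $Y_-(r_-)=Y_+(r_+)=0$.
\end{prop}

\begin{proof}
\emph{Step 1: the scales.} Let $M(y)=|\{r\in I:\Lambda(r)-\Lambda(r_0)\le y\}|$. Since $\Lambda'(r_0)=0$, we have $M(y)/y\to\infty$ as $y\to0$. By nearly maximizing $M(y)/y$ over $y\ge1/j$, we find $y_j\to0$ such that $M(y)/y\le2M(y_j)/y_j$ for all $y\ge y_j$. Choose $K_j\in(2\pi/\ell)\N$ with $y_j\le1/K_j\le2y_j$, and put $N_j=K_jM(1/K_j)$. Then $N_j\to\infty$, and
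\[
M(R/K_j)\le4R\,M(1/K_j)\qquad(R\ge1).
\]
By \eqref{tau} and a dyadic decomposition,
\[
\int_I\jb{\tau_j}^{-2}k\dd r\sim N_j,\qquad\int_{I\cap\{|\tau_j|\ge R\}}\jb{\tau_j}^{-2}k\dd r\lesssim\frac{N_j}R.
\]
By Prokhorov's theorem, \eqref{meas} holds along a subsequence with some $\mu\ne0$. This measure is carried by $\{r_0\}\times[0,\infty)$. Indeed, for each $\eta>0$ we have $\tau_j\to\infty$ uniformly on $\{|r-r_0|\ge\eta\}$, and $\tau_j\ge-C\eta$ on the rest of $I$. We regard $\mu$ as a measure in $\tau$, and set $\tau_0=\min\operatorname{supp}\mu$ and $\zeta_0=\tau_0+i\sigma_0$.

\emph{Step 2: a branch point.} By \eqref{bsigma} we have $U=\re\mathcal F$, where
\[
\mathcal F(\zeta)=\int\Big(\sqrt{1+\sigma_0^2/(\tau-\zeta)^2}-1\Big)\dd\mu(\tau).
\]
This function is holomorphic in the connected set $G=\mathbb H\setminus\{\re\zeta\ge\tau_0,\ \im\zeta\le\sigma_0\}$. We claim that it has no holomorphic extension to a disc about $\zeta_0$.

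The function $1+\sigma_0^2/(y-i\sigma_0)^2$ has a simple zero at $y=0$, with derivative $2i/\sigma_0$. For small $y>0$ its square root is therefore $y^{1/2}\Theta(y)$, where $\Theta$ is holomorphic near $0$ and $\Theta(0)\ne0$. Fix $\eta$ so small that $|\Theta-\Theta(0)|\le|\Theta(0)|/2$ in the disc of radius $2\eta$. The contribution of $\tau\ge\tau_0+\eta$ to $\mathcal F$ is holomorphic near $\zeta_0$. At $\zeta=\zeta_0-a$ with $a>0$ small, the rest is, up to an additive constant,
\[
\int_{[0,\eta)}(y+a)^{1/2}\Theta(y+a)\dd\mu(\tau_0+y).
\]
This expression is holomorphic for $|a|<\eta$, $a\notin(-\eta,0]$. Its jump across the slit at $a=-a'$ is
\[
2i\int_{[0,a')}(a'-y)^{1/2}\Theta(y-a')\dd\mu(\tau_0+y).
\]
The jump is nonzero for every $a'\in(0,\eta)$, because $\tau_0\in\operatorname{supp}\mu$. This proves the claim.

\emph{Step 3: zeros.} Let $\mathcal D_j$ be the upper left entry of $T_j(r_+,r_-)$. By Proposition~\ref{growth}, Lemma~\ref{zeros} applies with $c_j=N_j^{-1}\int_Ik$. Suppose that infinitely many $\mathcal D_j$ have no zero in a small disc $\mathcal B$ centred at $\zeta_0$. Then $U$ extends harmonically from the connected set $\mathcal B\cap G$ to $\mathcal B$. So $\mathcal F$ extends holomorphically, contrary to Step 2. Hence $\mathcal D_j$ has zeros $\zeta_j\to\zeta_0$. The solution with $Y(r_-)=(1,0)$ then has $Y_+(r_+)=0$.
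\end{proof}

\subsection{From the inner problem to the half-line}\label{s25}
Other radii may resonate with $r_0$, so the outer problem need not be invertible. We avoid inverting it by means of the following observation.

\begin{lemma}\label{dip}
Suppose that $\Lambda(r_\pm)\ne\Lambda(r_0)$ and that $\zeta_j$ stays in a compact subset of $\C_+$. Suppose that \eqref{Y} has a nontrivial solution with $|Y_-|\le|Y_+|$ at $r_-$ and $|Y_+|\le|Y_-|$ at $r_+$. Then, for some $c>0$,
\[
\log\|T_j(r_+,r_-;\zeta_j)\|\le\int_I\big(1+C\jb{\tau_j}^{-2}\big)k\dd r-cK_j.
\]
\end{lemma}

\begin{proof}
In fixed neighbourhoods of $r_\pm$ we have $|\tau_j|\gtrsim K_j$, so Lemma~\ref{cone} applies there. Normalize $Y$ by $\max_I|Y|=|Y(\hat r)|=1$. Then $|Y(r_\pm)|\le\ee^{-cK_j}$. Let $\tilde Y$ be a solution such that the matrix $\Psi=(Y,\tilde Y)$ is unitary at $\hat r$. We have $T_j(r_+,r_-)=\Psi(r_+)\Psi(r_-)^{-1}$ and $|\det\Psi|=1$. Therefore
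\[
\|T_j(r_+,r_-)\|\le|Y(r_+)||\tilde Y(r_-)|+|\tilde Y(r_+)||Y(r_-)|.
\]
It remains to bound $\tilde Y(r_\pm)$ by \eqref{crude}.
\end{proof}

\begin{proof}[End of the existence proof]
By Section~\ref{s23}, we may assume that $W'/\Omega'$ is not constant in any neighbourhood of $r_*$. Let $\epsilon\in(0,s/2)$. Choose an interval $I=[r_-,r_+]\subset(R_-,R_+)$ on which $\Omega'\ne0$ and $|\sigma-s|<\epsilon$, and such that $W'/\Omega'$ takes different values at the two endpoints. There is a sign $\varsigma=\pm1$ such that, for every $\chi$ strictly between these values, $\Lambda=\varsigma(W-\chi\Omega)$ satisfies $\Lambda'(r_-)<0<\Lambda'(r_+)$. The minimum of $\Lambda$ over $I$ is then attained only at interior points.

We choose $\chi$ with two further properties, each of which excludes only countably many values.
\begin{itemize}
\item The concave function $\chi\mapsto\min_I\varsigma(W-\chi\Omega)$ is differentiable at $\chi$. Its derivative then equals $-\varsigma\Omega(r)$ for every minimizer $r$. As $\Omega$ is injective on $I$, there is a unique minimizer $r_0$.
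\item The set $\{r>0:W'=\chi\Omega',\ \Omega'\ne0\}$ has measure zero. (These sets are disjoint for different $\chi$.)
\end{itemize}
Take $(\bar n,\bar\alpha)=\varsigma(\chi,1)$, and let $K_j$ be given by Proposition~\ref{inner}. Put $\alpha_j=\varsigma K_j$, and let $n_j$ be an integer nearest to $\chi\alpha_j$. Along a subsequence, \eqref{seq} holds and we have inner solutions at points $\zeta_j\to\zeta_0=\tau_0+i\sigma(r_0)\in\mathbb H$.

By the second property, $\Omega'=0$ almost everywhere on $E$, so $b\le0$ almost everywhere on $E$. Thus the function $U$ in \eqref{Uj} is harmonic in all of $\mathbb H$. Suppose that infinitely many $D_j$ have no zero in a disc about $\zeta_0$. Then Lemma~\ref{zeros} gives $U_j(\zeta_j)\to U(\zeta_0)$ along a subsequence.

On the other hand, Lemma~\ref{weyl}(ii) gives
\[
|D_j|\le K_j^C\,\|T_j(R_+,r_+)\|\,\|T_j(r_+,r_-)\|\,\|T_j(r_-,R_-)\|.
\]
Since $E\cap I=\{r_0\}$, we have $\int_I\jb{\tau_j}^{-2}k=o(K_j)$ and $U=U_{[R_-,r_-]}+U_{[r_+,R_+]}$. Apply Lemma~\ref{dip} to the middle matrix and Proposition~\ref{growth}(a) to the other two. This gives $\limsup U_j(\zeta_j)\le U(\zeta_0)-c$, a contradiction.

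Hence $D_j$ has zeros converging to $\zeta_0$. The corresponding growth rates tend to $\sigma(r_0)$, which is within $\epsilon$ of $s$. A diagonal argument as $\epsilon\to0$ completes the proof.
\end{proof}

\section{Proof of the converse and of Theorem~\ref{thm2}}\label{sec3}

Norms are taken in $L^2(r\dd r)$. Let $u,f$ be divergence-free and satisfy $(\lambda-L_{n,\alpha})u=f$. Since $v\cdot\nabla u-u\cdot\nabla v$ is divergence-free, we have $\nabla p=-2(1-\mathbb P)(u\cdot\nabla v)$. Together with the energy identity, this gives
\begin{equation}\label{energy}
\|p'\|+\|kp\|\lesssim\|u\|,\qquad\re\lambda\,\|u\|^2\le\frac12\int_0^\infty\Sigma|u|^2r\dd r+\|f\|\|u\|,
\end{equation}
uniformly in $n,\alpha,\lambda$.

\begin{prop}\label{approx}
Suppose that $\re\lambda_j\ge s>0$, $\|u_j\|=1$, and $f_j=(\lambda_j-L_{n_j,\alpha_j})u_j\to0$.
\begin{enumerate}
\item[(i)] If $|n_j|+|\alpha_j|\to\infty$, then $s\le\sigma_*$.
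\item[(ii)] If $(n_j,\alpha_j)\to(n,\alpha)$, then there is an unstable mode with wavenumbers $(n,\alpha)$ and growth rate at least $s$.
\end{enumerate}
\end{prop}

\begin{proof}
We pass to subsequences freely. Choose a compact interval $J\subset(0,\infty)$ outside which $\Sigma\le s$. By \eqref{energy}, $\re\lambda_j$ is bounded and
\begin{equation}\label{mass}
\int_J|u_j|^2\dd r\ge c>0.
\end{equation}

(i) Let $K_j=|n_j|+|\alpha_j|$, and assume that $(n_j,\alpha_j)/K_j\to(\bar n,\bar\alpha)$. Define $\Lambda,\bar k,b$ as in Section~\ref{sec2}. Let $J'\subset(0,\infty)$ be a compact interval containing $J$ in its interior, and choose $\epsilon_j>0$ with $\|f_j\|\le\epsilon_j\to0$. The function
\[
\rho_j=|u_j|^2+|p_j'|^2+K_j^2|p_j|^2+\epsilon_j^{-2}|f_j|^2
\]
is bounded in $L^1(J')$. We claim that there is $r_j\in J$ with
\[
\int_{J'}\frac{\rho_j\dd r}{1+K_j^2(r-r_j)^2}\le C\int_{|r-r_j|\le1/K_j}|u_j|^2\dd r.
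\]
Indeed, the integral of the left side over $r_j\in J$ is $O(1/K_j)$. By \eqref{mass}, that of the integral on the right is at least $c/K_j$.

Let $x=K_j(r-r_j)$, and renormalize so that $\int_{-1}^1|u_j|^2\dd x=1$. In the space $L^2(\jb x^{-2}\dd x)$ over the rescaled $J'$, the functions $u_j$, $K_jp_j$ and $\partial_x(K_jp_j)$ are bounded, and $f_j\to0$. By incompressibility, $\partial_xu_{j,r}$ is bounded there too. Also $\partial_x\gamma$ is uniformly bounded. If $|\gamma(r_j)|\to\infty$, then \eqref{lin} forces $u_j\to0$ in $L^2(-1,1)$, which is impossible. So we may assume that $r_j\to r\in J$ and that, locally uniformly,
\[
\gamma\to ax-\zeta,\qquad a=\Lambda'(r),\quad\im\zeta\ge s.
\]
The functions $u_{j,r}$ and $K_jp_j$ converge locally uniformly. By \eqref{lin}, $u_{j,\theta}$ and $u_{j,z}$ then converge in $L^2_{\rm loc}$.

The limit is nonzero. It solves \eqref{uP} and \eqref{sys} in the variable $x$, with $r$ frozen, $\gamma=ax-\zeta$, and $n,\alpha,k,g$ replaced by $\bar n,\bar\alpha,\bar k$ and $\bar g=a-2\bar n\Omega/r$. Eliminating $P$, we obtain $0\ne\psi\in L^2(\jb x^{-2}\dd x)$ with
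\begin{equation}\label{limit}
\psi_{xx}=\bar k^2\Big(1-\frac B{(ax-\zeta)^2}\Big)\psi,\qquad B=\Phi+\frac{2\bar n\Omega\bar g}{r\bar k^2}.
\end{equation}

Suppose that $a\ne0$. After a reflection in $x$ we may take $a>0$. Then $\psi/\gamma^2\in L^2$, and $\psi$ is tempered, so $\psi\in H^2$ and $\hat\psi\in L^1$. The identity $\gamma^{-2}=-\int_0^\infty y\,\ee^{-iy\gamma}\dd y$ gives
\[
(\bar k^2+\xi^2)|\hat\psi(\xi)|\lesssim\int_0^\infty y\,\ee^{-sy}|\hat\psi(\xi+ay)|\dd y\lesssim\mathcal I(\xi):=\int_\xi^\infty|\hat\psi|.
\]
Thus $|\mathcal I'|\lesssim\jb\xi^{-2}\mathcal I$ and $\mathcal I(+\infty)=0$. Gr\"onwall's inequality yields $\psi=0$, a contradiction.

Hence $a=0$ and $B=-b(r)$. Equation \eqref{limit} now has constant coefficients and a nonzero tempered solution. So $1+b(r)/\zeta^2\in(-\infty,0]$. This implies $s^2\le(\im\zeta)^2\le b(r)$, and $b(r)\le\sigma_*^2$ by \eqref{bsigma}.

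(ii) The operators $L_{n_j,\alpha_j}$ are uniformly bounded, so we may assume that $\lambda_j\to\lambda$. If $(n,\alpha)\neq0$, then $u_{j,r}$ and $p_j$ are bounded in $H^1_{\rm loc}(0,\infty)$. As above, $u_j$ converges in $L^2_{\rm loc}$. The limit is nonzero by \eqref{mass}, and it is the required mode.

If $(n,\alpha)=0$, then $(ru_{j,r})'$ and $(\alpha_jp_j)'$ tend to $0$ in $L^2_{\rm loc}$. So $u_{j,r}\to c_1/r$ and $\alpha_jp_j\to c_2$ locally uniformly. Both limits belong to $L^2(r\dd r)$, so they vanish. Then \eqref{lin} gives $u_j\to0$ in $L^2_{\rm loc}$, contrary to \eqref{mass}. This case therefore does not occur.
\end{proof}

Part (i) with $f_j=0$ gives the converse in Theorem~\ref{thm1}, whose proof is now complete.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $s>S$. By Section~\ref{sec2} we have $S\ge\sigma_*$. Since $\mathcal A$ is closed, Proposition~\ref{approx} gives
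\[
\|u\|\le C\|(\lambda-L_{n,\alpha})u\|\qquad\text{for all }\re\lambda\ge s,\ (n,\alpha)\in\Z\times\mathcal A.
\]
The operator $\lambda-L_{n,\alpha}$ is invertible for large $\re\lambda$. By the method of continuity it is invertible for all $\re\lambda\ge s$. By Plancherel's theorem, the resolvent of $L$ is bounded on this half-plane. Finally, $L$ is a bounded perturbation of a skew-adjoint operator, so it generates a $C_0$-group. The Gearhart--Pr\"uss theorem \cite[Theorem V.1.11]{EN} says that a $C_0$-semigroup on a Hilbert space decays exponentially if the resolvent of its generator is bounded on the right half-plane. We apply it to $L-s$.
\end{proof}

\section{Proof of Theorem~\ref{thm3}}\label{sec4}

We use the notation of Section~\ref{sec2} with $K_j=n$, $d_j=0$ and $(\bar n,\bar\alpha)=\pm(1,\beta)$. The sign is chosen so that $\bar\alpha W-\bar n\Omega$ has a minimum at $r_0$. Complex conjugation maps a mode with parameters $(n,\alpha,\omega)$ to one with $(-n,-\alpha,-\bar\omega)$. So it is enough to prove the assertions with $\Lambda$ denoting $\bar\alpha W-\bar n\Omega$ and with $\Lambda_2>0$. We take $\delta=\sigma_0/2$ and a small interval $I=[r_-,r_+]\subset(R_-,R_+)$ about $r_0$. On $I$ we have $\tau=n(\Lambda-\Lambda(r_0))\sim n(r-r_0)^2$.

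\subsection{The inner equation}
Let $\bar g=\Lambda'-2\bar n\Omega/r$, and define $B(r)$ by the formula in \eqref{limit}. Then $B\in C^2(I)$ and $B(r_0)=-\sigma_0^2$. With $\mathcal S=1/(r\bar k^2)$, eliminating $P$ from \eqref{sys} gives
\[
(\mathcal S\psi')'=\Big(\frac{n^2}r\Big(1-\frac B{\gamma^2}\Big)+\frac{n(\bar g\mathcal S)'}\gamma\Big)\psi.
\]
Put $\phi=\mathcal S^{1/2}\psi$, $\xi=n^{3/4}(r-r_0)$ and $\zeta=i\sigma_0+n^{-1/2}\nu$. We restrict $\nu$ to a fixed disc centred at $0$ which contains
\[
\nu_m:=(2m-1)\frac{\sigma_0\varrho}{2ik_0^2}=(1-i)(2m-1)\Big(\frac{\sigma_0\Lambda_2}{8k_0^2}\Big)^{1/2}.
\]
On the rescaled interval $I_n$ the equation becomes $\phi_{\xi\xi}=q_n\phi$, where $q_n=n^{1/2}\bar k^2(1-B/\gamma^2)+O(n^{-1/2})$ is holomorphic in $\nu$. For $\tau\geq0$ we have
\[
1+\frac{\sigma_0^2}{(\tau-i\sigma_0)^2}=\frac{\tau(\tau^3+3\sigma_0^2\tau+2i\sigma_0^3)}{(\tau^2+\sigma_0^2)^2}=\frac{2i\tau}{\sigma_0}+O(\tau^2).
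\]
Moreover $n^{1/2}|B-B(r_0)|/|\gamma|^2\lesssim\tau^{1/2}\jb\tau^{-2}\lesssim1$. Together with Taylor's formula, these facts give, on all of $I_n$,
\begin{gather}
\re(\ee^{-i\pi/4}q_n)\ge c\min\{\xi^2,n^{1/2}\}-C,\label{coer}\\
q_n=\varrho^2\xi^2-\frac{2ik_0^2}{\sigma_0}\nu+q_1n^{-1/4}\xi+O(n^{-1/2}\jb\xi^4),\qquad q_1=\frac{k_0^2B'(r_0)}{\sigma_0^2}.\label{expand}
\end{gather}
The limiting equation $\phi_{\xi\xi}=(\varrho^2\xi^2-2ik_0^2\nu/\sigma_0)\phi$ is solved by $w_m$ when $\nu=\nu_m$.

Fix $\xi_0$ such that the right side of \eqref{coer} is at least $1$ for $|\xi|\ge\xi_0$ and large $n$. Let $\phi_n^+$ be a nontrivial solution vanishing at the right end of $I_n$. Testing with $\ee^{-i\pi/4}\overline{\phi_n^+}$ gives
\[
\|\phi_n^+\|^2_{H^1(I_n\cap\{\xi>\xi_0\})}\lesssim|\phi_n^+(\xi_0)|\,|\partial_\xi\phi_n^+(\xi_0)|.
\]
We may thus normalize $\phi_n^+(\xi_0)=1$. The equation on $[\xi_0,\xi_0+1]$ bounds $|\partial_\xi\phi_n^+(\xi_0)|$ by the $H^1$ norm, so both are bounded. Hence $\phi_n^+$ converges, locally uniformly in $(\xi,\nu)$ and with its $\xi$-derivative, to the $H^1(\xi_0,\infty)$ solution of the limiting equation with value $1$ at $\xi_0$. That solution is unique, by the same energy estimate. We construct $\phi_n^-$ on the left in the same way.

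The limit of the Wronskians of $\phi_n^\pm$ vanishes at $\nu_m$. It does not vanish at $\nu=0$, since $\re(\ee^{-i\pi/4}\varrho^2)>0$. By Hurwitz's theorem there are $\nu^{(n)}\to\nu_m$ for which there is a solution $\phi_n$ vanishing at both ends of $I_n$. These solutions are bounded in $H^1(I_n)$ and converge locally uniformly to a nonzero multiple of $w_m$.

To obtain the rate, let $\tilde w(\xi)=w_m(\xi+q_1n^{-1/4}/(2\varrho^2))$. This complex shift absorbs the linear term in \eqref{expand}. Multiply the equation for $\phi_n$ by $\tilde w$ and integrate by parts. The boundary terms are $O(\exp(-cn^{3/2}))$, and we find
\[
(\nu^{(n)}-\nu_m)\int_{I_n}\phi_n\tilde w\dd\xi=O(n^{-1/2}).
\]
The integral converges to a nonzero multiple of $\int_\R w_m^2$, which is nonzero by a rotation of the contour, as in \cite{AO}. So $\zeta_n:=i\sigma_0+n^{-1/2}\nu^{(n)}$ satisfies $\zeta_n=i\sigma_0+n^{-1/2}\nu_m+O(n^{-1})$.

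\subsection{The eigenvalue}
We may assume that $\kappa\le1/2$ in \eqref{sublevel} for $J=[R_-,R_+]$. Then $\int_J\jb\tau^{-2}k\lesssim N:=n^{1-\kappa}$. Let $\tilde D$ be the Evans function multiplied by $\exp(-\int_Jk)$. Fix a disc $\mathcal B\Subset\mathbb H$ containing $i\sigma_0$ and $iy_0$. Then
\[
\log|\tilde D|\le CN\ \text{ in }\mathcal B,\qquad\log|\tilde D(iy_0)|\ge-CN,\qquad\log|\tilde D(\zeta_n)|\le-cn.
\]
The first bound follows from \eqref{crude} and Lemma~\ref{weyl}, and the second from \eqref{Fj} and \eqref{Dlow}. For the third we also use Lemma~\ref{dip}, which applies because $\psi(r_\pm)=0$ implies $|Y_+|=|Y_-|$ at $r_\pm$.

In $\mathcal B$, write $CN-\log|\tilde D|$ as a nonnegative harmonic function plus the sum of the Green functions with poles at the zeros of $\tilde D$. Let $\epsilon$ be the smaller of $1/2$ and the distance from $\zeta_n$ to these zeros. By Harnack's inequality and the formula for the Green function, the value of each term at $\zeta_n$ is at most $C\log(1/\epsilon)$ times its value at $iy_0$. Hence $n\lesssim N\log(1/\epsilon)$. So $\tilde D$ has a zero within $\exp(-cn^\kappa)$ of $\zeta_n$, which proves the expansion of $\omega$.

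\subsection{The eigenfunction}
Assume that $\Lambda(r)\ne\Lambda(r_0)$ for $r\ne r_0$, and normalize the mode by $\|u\|=1$. Let $0\le\eta\le1$ be any smooth cutoff supported in $I$ and equal to $1$ near $r_0$. On $J\cap\operatorname{supp}(1-\eta)$ we have $|\gamma|\gtrsim n$. By \eqref{lin} and \eqref{energy}, the $L^2$ norm of $u$ on this set is $O(1/n)$, and $\|p\|_{L^2(I)}=O(1/n)$. Test \eqref{lin} with $(1-\eta)\bar u$ and use $\Sigma\le\delta$ off $J$. This gives $\int(1-\eta)|u|^2r\dd r=O(1/n)$, so the energy concentrates at $r_0$.

Now let $\tilde\phi(\xi)=n^{-3/8}\phi(r)$. In $L^2(I_n)$ we have $\tilde\phi=O(1)$ and, by incompressibility, $\tilde\phi_\xi=O(n^{1/4})$. Test the inner equation with $\ee^{-i\pi/4}\eta^2\overline{\tilde\phi}$. The cutoff produces errors $O(n^{-1/2})$. By \eqref{coer}, $\eta\tilde\phi$ is bounded in $H^1(\R)$ and precompact in $L^2(\R)$. Each limit solves the limiting equation with $\nu=\nu_m$, so it is a multiple of $w_m$.

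Finally, \eqref{uP} and \eqref{sys} give $|u|\lesssim|\phi|+|\partial_r\phi|/n$ on $I$. The second term is $O(n^{-1/4})$ in $L^2(\{\eta=1\})$. Since the energy concentrates at $r_0$, no limit of $\eta\tilde\phi$ is zero. This completes the proof.\qed

\section{Proof of Corollary~\ref{cor}}\label{sec5}

We use the following result \cite[Theorem 1.2]{AO}. Let $v$ satisfy the smoothness and decay hypotheses of the corollary, and let $Q\in(1,2)$. Suppose that the linearized vorticity equation on $\R^2\times\T$ has a divergence-free eigenfunction $\varpi\in L^Q$, with $v\cdot\nabla\varpi\in L^Q$, whose eigenvalue has positive real part. Then the conclusion of the corollary holds.

The hypotheses on $v$ imply Assumption H. By Section~\ref{sec2} there is an unstable mode $u$ with $\alpha\in2\pi\Z\setminus\{0\}$. For $r>0$, its vorticity $\varpi$ satisfies
\[
i\gamma\varpi-\varpi_r(r\Omega'e_\theta+W'e_z)=(\curl v)\cdot\nabla u-u\cdot\nabla\curl v.
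\]
The left side is a triangular matrix with bounded inverse applied to $\varpi$. Since $\curl v=-W'e_\theta+Ze_z$, the right side involves no radial derivative of $u$, and it is $O(\jb r^{-c}|u|)$. So $|\varpi|\lesssim\jb r^{-c}|u|$. The distribution $\curl u\in H^{-1}$ has no part supported on the axis. By H\"older's inequality, $\varpi\in L^2\cap L^Q$ for $Q<2$ close to $2$. Also $v\cdot\nabla\varpi=i(\alpha W-n\Omega)\varpi+\Omega e_z\times\varpi\in L^Q$. As $\alpha\ne0$, the field $u$ is the Biot--Savart velocity of $\varpi$. The cited theorem therefore applies. The claim about the Batchelor vortex follows from the appendix.\qed

\appendix
\section{The Batchelor vortex}\label{app}

For \eqref{batchelor} we have $Z=2q\ee^{-r^2}$ and $W'=-2r\ee^{-r^2}$. The ratio
\[
\beta(r):=\frac{\Omega'(r)}{W'(r)}=q\,\frac{\ee^{r^2}-1-r^2}{r^4}
\]
increases from $q/2$ to $\infty$, with $\beta'>0$. Evaluating \eqref{bsigma} with $(\bar n,\bar\alpha)=(1,\beta(r))$ gives
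\[
\sigma(r)^2=\max\Big\{0,\ \frac{4q\beta(1-q\beta)\,\ee^{-r^2}(1-\ee^{-r^2})}{1+\beta^2r^2}\Big\},\qquad\beta=\beta(r).
\]
So $\sigma(r)>0$ exactly when $\beta(r)<1/q$. Consequently $\sigma_*>0$ if and only if $q<\sqrt2$.

For such $q$, take any $\beta\in(q/2,1/q)$, and define $r_0$ by $\beta(r_0)=\beta$. The function $\Lambda=\beta W-\Omega$ satisfies $\Lambda'(r)=W'(r)(\beta-\beta(r))$. Hence $r_0$ is its strict global minimum, and $\Lambda''(r_0)>0$. Both parts of Theorem~\ref{thm3} apply. The Batchelor vortex thus has the full family of ring modes for every $0<q<\sqrt2$ and every ratio $\beta\in(q/2,1/q)$.

\end{document}
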